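\documentclass{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\G}{\mathsf{G}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\Ss}{\mathsf{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Isom}{\mathsf{Isom}}
\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\met}{\mathrm{g}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\Ric}{Ric}
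\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\dv}{div}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{assumptionS}{Assumption S}
\numberwithin{equation}{section}

\title{Splitting Einstein manifolds with symmetries of finite covolume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if a closed group of isometries of a complete negative-Einstein manifold has finite covolume, and is either connected or unimodular, then the orbits of its identity component split off as a Riemannian factor. This extends the splitting theorem of Martinez Wagner to non-compact orbit spaces and to groups with infinitely many components. In particular, a locally irreducible complete negative-Einstein manifold of finite volume with a non-zero local Killing field is locally symmetric. For a simply connected manifold whose full isometry group has finite covolume, we show that the splitting can fail only by a harmonic twist.
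\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By a \emph{negative-Einstein} manifold we mean a connected Riemannian manifold $(M,\met)$ with $\ric=\lambda\met$ for a constant $\lambda<0$. Martinez Wagner \cite{MW26} recently proved the following conjecture of B\"ohm and Lafuente \cite{BL25}: if a \emph{connected} closed subgroup $\G\subseteq\Isom(M)$ has \emph{compact} orbit space, then $M$ is the Riemannian product of a $\G$-orbit and a compact manifold. Here we relax both hypotheses.

Let $M$ be complete, with Ricci curvature bounded below. We say that a closed subgroup $\G\subseteq\Isom(M)$ has \emph{finite covolume}, or is \emph{cofinite}, if Brownian motion on $M/\G$ has a stationary distribution. That is, there is a Borel probability measure $m$ on $M/\G$ with
\begin{equation}\label{eq:stationary}
\int e^{t\Delta}\varphi\,dm=\int\varphi\,dm
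\end{equation}
for all $t>0$ and all bounded continuous $\G$-invariant functions $\varphi$. Every cocompact group is cofinite. A discrete group $\Gamma$ is cofinite exactly when $M/\Gamma$ has finite volume, and a closed group containing a cofinite one is cofinite (Section~\ref{sec:cofinite}).

We write $\G^o$ for the identity component of $\G$, and call $\G$ \emph{almost inner} if $\Ad(\G^o)$ has finite index in $\Ad(\G)$. Every group with finitely many components is almost inner.

\begin{maintheorem}\label{thm:A}
Let $M$ be a complete negative-Einstein manifold, and let $\G\subseteq\Isom(M)$ be a cofinite closed subgroup which is almost inner or unimodular. Then $M$ is a Riemannian product $H\times B$, where $\G^o$ acts transitively on $H$ and trivially on $B$. Moreover:
\begin{enumerate}
\item $H$ is isometric to a simply connected solvable Lie group with a left-invariant metric, and $\G^o$ is centerless;
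\item the quotient of $B$ by the discrete group $\G/\G^o$ has finite volume;
\item if $\G$ is unimodular, then $\G^o$ is semisimple and $H$ is a symmetric space of non-compact type.
\end{enumerate}
\end{maintheorem}

Either factor may be a point. We assume no bound on the sectional curvature or the injectivity radius, and nothing about the orbit types.

For $\G$ connected and cocompact, Theorem~\ref{thm:A} is the equivariant splitting theorem of \cite{MW26}, whose unimodular case is due to \cite{BL25}. For $\G$ connected and transitive it is the Alekseevskii conjecture, proved in \cite{BL23}. Our proof borrows several ideas from these papers, but does not rely on their theorems.

\subsubsection*{Manifolds of finite volume:}
The isometry group of the universal cover of a closed manifold usually has infinitely many components, so the results just quoted do not apply to it. It is unimodular, however, and we obtain the following.

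\begin{maincorollary}\label{cor:B}
Every complete negative-Einstein manifold of finite volume is finitely covered by a Riemannian product $M_1\times M_2$, where $M_1$ is locally symmetric and the universal cover of $M_2$ has discrete isometry group. In particular, if the manifold is locally irreducible and some open subset carries a non-zero Killing field, then it is locally symmetric.
\end{maincorollary}

For compact complex manifolds with ample canonical bundle, the corresponding holomorphic statement is the theorem of Nadel \cite{Nad90} and Frankel \cite{Fra95}. Related results hold under non-positive sectional curvature \cite{Ebe82} and for closed aspherical manifolds \cite{FW08}. The closed locally homogeneous case is \cite[Corollary~D]{BL23}. To our knowledge, Corollary~\ref{cor:B} is new even for closed manifolds.

\subsubsection*{Bounded domains:}
The Frankel--Nadel theorem settled Kazhdan's conjecture that an irreducible bounded domain with a compact quotient and non-discrete automorphism group is symmetric. Its analogue for quotients of finite K\"ahler--Einstein volume is a long-standing problem. Kuai, Liu and Wu \cite{KLW} solved it for contractible uniformly squeezing domains. Every bounded pseudoconvex domain has a complete negative K\"ahler--Einstein metric \cite{MY83}, so the next result applies to all of them.

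\begin{maincorollary}\label{cor:C}
Let $\Omega$ be a connected complex manifold with a complete negative K\"ahler--Einstein metric. Suppose that $\Omega/\Gamma$ has finite volume for some discrete subgroup $\Gamma\subseteq\Aut(\Omega)$. Then $\Omega$ is biholomorphic to the product of a bounded symmetric domain and a complex manifold with discrete automorphism group.
\end{maincorollary}

\subsubsection*{The role of the hypotheses:}
Cofiniteness cannot be omitted, as a horospherical subgroup acting on hyperbolic space shows. The algebraic condition on $\G$ cannot be omitted either, even if $\G=\Isom(M)$ acts cocompactly. Our second theorem describes what happens without it. For a vector space $V$, let $(\cP(V),\met_{\mathrm{sym}})$ be the symmetric space of inner products on $V$ (Appendix~\ref{app}).

\begin{maintheorem}\label{thm:D}
Let $M$ be complete and simply connected with $\ric=-\met$, and suppose that $\G=\Isom(M)$ is cofinite. Then $M$ is isometric to $(\Ss\times B,\Phi+\met_B)$, where $\Ss$ is a simply connected solvable Lie group, $(B,\met_B)$ is complete, and $\Phi:B\to\cP(\fs)$ is a family of left-invariant metrics on $\Ss$. Moreover:
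\begin{enumerate}
\item the slices $\Ss\times\{y\}$ are the $\G^o$-orbits, and they are minimal, pairwise isometric, and Einstein with constant $-1$;
\item $\Phi$ is harmonic, and $\ric^B=-\met_B+\Phi^*\met_{\mathrm{sym}}$;
\item the quotient of $B$ by $\G/\G^o$ has finite volume.
\end{enumerate}
If $\dim M\leq4$, then $\Phi$ is constant. In every dimension at least $5$ there are examples with $M/\G$ compact and $\Phi$ non-constant.
\end{maintheorem}

The system in (ii) is the harmonic-Einstein system of Lott \cite{Lot07}. Lafuente and Thompson \cite{LT25} derived it for affine expanding solitons on nilpotent bundles over closed manifolds, solved it over surfaces, and extended the solutions to Einstein metrics. The examples we use are instances of their construction.

\subsection{Outline of the proof of Theorem A}
Rescale so that $\ric=-\met$. The measure $m$ lifts to $e^{-f}d\mathrm{vol}$ on $M$, where $e^{-f}$ is harmonic. This is analogous to Garnett's harmonic measures \cite{Gar83}, and it takes the place of the modified Helmholtz decomposition of \cite{BL23}.

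Let $\N$ be the nilradical of $\G^o$. Using work of Lauret \cite{Lau10}, B\"ohm and Lafuente attach to the $\N$-orbits a positive definite endomorphism $\beta$ and a weighted logarithmic volume $b$, with $\Delta b\geq\Tr\beta$. Our central identity is
\begin{equation}\label{eq:central}
\int\Bigl(\|\Hess f-\beta\|^2+(\Delta b-\Tr\beta)\Bigr)\,dm=0 .
\end{equation}
It leads to the rigidity of the $\N$-action, which \cite{BL23} established for connected groups with compact smooth orbit space.

The main difficulty is to integrate by parts with no control on the orbits at infinity. We use the following observation. If $\eta$ is an invariant function, then the derivative of the orbit metric along $\nabla\eta$ is twice the vertical part of $\Hess\eta$. A lower Ricci bound suffices to produce invariant cut-off functions whose Hessians tend to zero in $L^2(m)$, so the boundary terms vanish. This also gives a Liouville theorem, which we use where \cite{MW26} uses the maximum principle.

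As in \cite{MW26}, we next treat the case where $\G^o$ is solvable. We show that the Killing fields in $\g$ tangent to an $\N$-horizontal leaf $\Sigma$ are parallel on $\Sigma$, using the harmonic one-forms of \cite[Section~9]{MW26}. If $\G$ is almost inner, the convexity argument of \cite[Section~8]{MW26} then gives the splitting. Finally, we reduce to the solvable case by passing to the normalizer of a suitable solvable subalgebra.

\subsection{Organization of the article}
Section~\ref{sec:cofinite} develops the analysis on $M/\G$, and Section~\ref{sec:nil} treats the nilradical. Sections~\ref{sec:parallel} and~\ref{sec:solvable} prove the solvable case of Theorem~\ref{thm:A}. Section~\ref{sec:general} proves the general case and the corollaries, and Section~\ref{sec:twisted} proves Theorem~\ref{thm:D}. Appendix~\ref{app} collects the formulas on $\cP(V)$ used from Section~\ref{sec:nil} on.

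\section{Cofinite isometric actions}\label{sec:cofinite}

In this section $M$ is complete and connected with $\ric\geq-\met$, and $\G\subseteq\Isom(M)$ is closed, so that it acts properly. \emph{Invariant} means $\G$-invariant. We use three standard consequences of the Ricci bound for the heat kernel $p_t$; see \cite{LY86,BGL14}.
\begin{enumerate}[label=(H\arabic*)]
\item Bounded solutions of the heat equation are determined by their initial values. In particular, $e^{t\Delta}1=1$.
\item The integral $\int p_t(x,y)\,d(x,y)\,dy$ is bounded uniformly in $x\in M$ and $t\leq2$.
\item The operator $e^{t\Delta}$ increases Lipschitz constants by a factor of at most $e^t$.
\end{enumerate}
Fix a left Haar measure $dg$ on $\G$, and put $\delta(g):=|\det\Ad(g)|$. The \emph{average} of a function $\varphi$ on $M$ is the invariant function $\varphi^{\G}(x):=\int_\G\varphi(g^{-1}x)\,dg$. Averaging commutes with $\Delta$ and $e^{t\Delta}$, and $(\varphi\circ g)^\G=\delta(g)^{-1}\varphi^\G$.

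\subsection{Stationary measures}

\begin{lemma}\label{lem:cofinite}
\leavevmode
\begin{enumerate}
\item If $M/\G$ is compact, or if $\G$ is discrete and $M/\G$ has finite volume, then $\G$ is cofinite.
\item Let $\PP\subseteq\G$ be a closed subgroup. If $\PP$ is cofinite, then so is $\G$. The converse holds if $\G/\PP$ is compact.
\item If $\G$ is cofinite, then so is the group $\widetilde\G$ of all lifts of its elements to the universal cover $\widetilde M$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operators $e^{t\Delta}$ act by duality on probability measures on $M/\G$, as commuting weakly continuous affine maps. If $M/\G$ is compact, the Markov--Kakutani theorem gives a fixed point. If $\G$ is discrete, the volume measure of $M/\G$ satisfies \eqref{eq:stationary}, because $\int_{M/\G}\varphi^\G=\int_M\varphi=\int_Me^{t\Delta}\varphi$ for $\varphi\geq0$. This proves (i).

In (ii), a stationary measure on $M/\PP$ pushes forward to one on $M/\G$. Conversely, let $m$ be stationary on $M/\G$, and let $\G/\PP$ be compact. Then $M/\PP\to M/\G$ is a proper surjection. So the probability measures on $M/\PP$ that project to $m$ form a non-empty convex set, which is weakly compact by Prokhorov's theorem. The semigroup preserves this set, and Markov--Kakutani applies again.

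For (iii), we have $\widetilde M/\widetilde\G=M/\G$, and the two semigroups agree there by (H1).
\end{proof}

From now on $\G$ is cofinite and $m$ is a stationary probability measure.

\begin{prop}\label{prop:f}
There is a smooth function $f$ on $M$ such that
\begin{equation}\label{eq:unfold}
\int\varphi^\G\,dm=\int_M\varphi\,e^{-f}d\mathrm{vol}\qquad\text{for all }\varphi\in C_c(M).
\end{equation}
It has bounded gradient, and satisfies $\Delta f=\|\nabla f\|^2$ and $f(gx)=f(x)-\log\delta(g)$. If $W$ is an invariant vector field whose support is compact modulo $\G$, then
\begin{equation}\label{eq:div}
\int\bigl(\dv W-\ip{\nabla f}{W}\bigr)\,dm=0 .
\end{equation}
\end{prop}

\begin{proof}
The left-hand side of \eqref{eq:unfold} defines a non-zero Radon measure on $M$. For $\varphi\in C_c^\infty(M)$, average the identity $e^{t\Delta}\varphi-\varphi=\int_0^te^{s\Delta}\Delta\varphi\,ds$ and integrate against $m$. By \eqref{eq:stationary} we get $\int(\Delta\varphi)^\G dm=0$. By Weyl's lemma the measure has a harmonic density, which is positive by the maximum principle. Call it $e^{-f}$. Harmonicity means that $\Delta f=\|\nabla f\|^2$, and $\nabla f$ is bounded by the Cheng--Yau gradient estimate \cite{CY75}. The transformation rule for $f$ follows from the one for averages.

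Put $\dv_fW:=e^f\dv(e^{-f}W)$, and choose $c\in C_c^\infty(M)$ with $c^\G=1$ near the support of $W$. Then
\[
(\dv_f(cW))^\G=c^\G\dv_fW+\ip{\nabla c^\G}{W}=\dv_fW .
\]
So \eqref{eq:div} follows from \eqref{eq:unfold} and the divergence theorem on $M$.
\end{proof}

In particular, $m$ has full support and $\nabla f$ is invariant. Put $\Delta_f\varphi:=\Delta\varphi-\ip{\nabla f}{\nabla\varphi}$, so that $\Delta_ff=0$. Let $\eta$ be invariant, with compact support modulo $\G$. Applying \eqref{eq:div} to $\eta\nabla\varphi$ and to $\eta\varphi\nabla f$ gives
\begin{align}
\int\eta\,\Delta_f\varphi\,dm&=-\int\ip{\nabla\eta}{\nabla\varphi}\,dm&&\text{if $\nabla\varphi$ is invariant},\label{eq:parts1}\\
\int\eta\,\ip{\nabla f}{\nabla\varphi}\,dm&=-\int\varphi\,\ip{\nabla f}{\nabla\eta}\,dm&&\text{if $\varphi$ is invariant}.\label{eq:parts2}
\end{align}

\subsection{Cut-off functions}

\begin{lemma}\label{lem:cutoff}
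There are smooth invariant functions $0\leq\eta_j\leq1$, with compact support modulo $\G$, which increase pointwise to $1$ and satisfy
\[
\sup\bigl(\|\nabla\eta_j\|+|\Delta\eta_j|\bigr)\to0,\qquad\int\|\Hess\eta_j\|^2\,dm\to0 .
\]
\end{lemma}

\begin{proof}
Let $r$ be the distance to a fixed orbit, and put $\rho:=\int_1^2e^{t\Delta}r\,dt$. This function is smooth, invariant and non-negative. By (H2), both $\rho-r$ and $\Delta\rho=e^{2\Delta}r-e^{\Delta}r$ are bounded. By (H3), so is $\nabla\rho$. Let $\chi$ be a smooth non-increasing function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set $\eta_j:=\chi(\rho/j)$.

Only the last assertion remains to be checked. For $\eta=\eta_j$, Bochner's formula gives
\[
\|\Hess\eta\|^2\leq\tfrac12\Delta\|\nabla\eta\|^2-\ip{\nabla\eta}{\nabla\Delta\eta}+\|\nabla\eta\|^2 .
\]
The first term on the right has integral zero, by \eqref{eq:div} applied to $\nabla\|\nabla\eta\|^2+\|\nabla\eta\|^2\nabla f$. By \eqref{eq:parts1}, the other two have integral $\int(\Delta\eta\,\Delta_f\eta+\|\nabla\eta\|^2)\,dm$. This tends to zero because $\nabla f$ is bounded.
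\end{proof}

\begin{lemma}\label{lem:bochner}
We have $\int\|\Hess f\|^2dm\leq\int\|\nabla f\|^2dm$, with equality if $\ric=-\met$.
\end{lemma}

\begin{proof}
The function $q:=\|\nabla f\|^2=\Delta f$ is bounded and invariant, and Bochner's formula reads
\[
\|\Hess f\|^2+\ric(\nabla f,\nabla f)=\tfrac12\Delta_fq-\tfrac12\ip{\nabla f}{\nabla q}.
\]
By \eqref{eq:parts1} and \eqref{eq:parts2}, the integral of the right-hand side against $\eta_j\,dm$ is $\frac12\int q\,\Delta\eta_j\,dm$, which tends to zero. The claim follows by monotone convergence.
\end{proof}

\subsection{A Liouville theorem}

\begin{definition}
A smooth function $\varphi$ on $M$ with invariant gradient is \emph{tame} if there is a constant $C$ such that the pointwise inequality
\[
|\ip{\nabla\varphi}{\nabla\eta}|\leq C\bigl(\|\nabla\eta\|+\|\Hess\eta\|\bigr)
\]
holds for $\eta=f$ and for every smooth invariant function $\eta$.
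\end{definition}

Tame functions form a vector space containing $f$. If $\varphi$ is tame, then Lemmas~\ref{lem:cutoff} and~\ref{lem:bochner} give
\begin{equation}\label{eq:tame}
\ip{\nabla\varphi}{\nabla f}\in L^1(m),\qquad\int|\ip{\nabla\varphi}{\nabla\eta_j}|\,dm\to0 .
\end{equation}

\begin{prop}\label{prop:liouville}
Let $\varphi$ be tame.
\begin{enumerate}
\item If $\Delta\varphi\geq0$, then $\int\Delta\varphi\,dm=\int\ip{\nabla f}{\nabla\varphi}\,dm$.
\item If $\varphi$ is invariant, then $\int\ip{\nabla f}{\nabla\varphi}\,dm=0$.
\item If $\varphi$ is invariant, and either $\Delta\varphi\geq0$ or $\Delta_f\varphi\geq0$, then $\varphi$ is constant.
\end{enumerate}
\end{prop}

\begin{proof}
For (i), take $\eta=\eta_j$ in \eqref{eq:parts1}, and use \eqref{eq:tame} and monotone convergence.

For (ii), apply \eqref{eq:parts2} to $\eta_j$ and the bounded function $k\arctan(\varphi/k)$. Letting $j\to\infty$ gives $\int(1+\varphi^2/k^2)^{-1}\ip{\nabla f}{\nabla\varphi}\,dm=0$. Now let $k\to\infty$. Both limits are justified by dominated convergence.

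For (iii), let $\mathcal L$ be the operator $\Delta$ or $\Delta_f$ in question, and let $\chi(t):=\log(1+e^t)$. Since $0<\chi'<1$, the invariant function $\psi:=\chi(\varphi)$ is tame, and $\mathcal L\psi\geq\chi''(\varphi)\|\nabla\varphi\|^2\geq0$. Also $\int\mathcal L\psi\,dm=0$. For $\Delta$ this follows from (i) and (ii), and for $\Delta_f$ from \eqref{eq:parts1} and \eqref{eq:tame}. As $\chi''>0$, we conclude that $\nabla\varphi=0$.
\end{proof}

\begin{corollary}\label{cor:volume}
\leavevmode
\begin{enumerate}
\item If $\G$ is unimodular, then $f$ is constant. In particular, if $\G$ is discrete, then $M/\G$ has finite volume.
\item Suppose that $M\to B:=M/\G^o$ is a Riemannian submersion with minimal fibers, and that $\ric^B\geq-\met_B$. Then the quotient of $B$ by $\G/\G^o$ has finite volume.
\end{enumerate}
\end{corollary}

\begin{proof}
If $\delta=1$, then $f$ is invariant, tame and subharmonic, hence constant. For discrete $\G$, equation \eqref{eq:unfold} then says that $m$ is a multiple of the volume measure.

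In (ii), the group $\G/\G^o$ acts properly on the complete manifold $B$, so its image in $\Isom(B)$ is discrete. Since the fibers are minimal, the projection intertwines the Laplacians, and by (H1) also the heat semigroups. Hence this image is cofinite, and (i) applies to it.
\end{proof}

\section{The action of the nilradical}\label{sec:nil}

In this section $M$ is complete with $\ric=-\met$, and $\G$ is a cofinite closed subgroup of $\Isom(M)$. We assume that the connected nilradical $\N$ of $\G^o$ is non-trivial. It is closed and normal in $\G$. Since $\delta=1$ on $\N$, the function $f$ is $\N$-invariant.

\subsection{O'Neill's formulas}
Let a connected Lie group $\mathsf K$ act freely, properly and isometrically on an open subset of $M$. The map sending $U\in\mathfrak k$ to its Killing field $U^*$ identifies each vertical space with $\mathfrak k$, and we use this identification throughout. The orbit metrics become a map $h$ into $\cP(\mathfrak k)$, given by $h_x(U,V):=\ip{U^*}{V^*}_x$. It satisfies $h_{gx}=\Ad(g)\cdot h_x$ for every isometry $g$ normalizing $\mathsf K$.

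For horizontal $X$, let $L_XU$ be the vertical part of $\nabla_UX$. Then $dh(X)=2h(L_X\cdot,\cdot)$. In the conventions of Appendix~\ref{app}, this says that $dh(X)=L_X$. The mean curvature vector $\nu$ of the orbits satisfies $\ip\nu X=-\Tr L_X$.

Let $\{X_i\}$ be a horizontal orthonormal frame. Let $\tau$ be the sum of the covariant accelerations of $h$ along the geodesics with initial velocities $X_i$. Equivalently, $\tau$ is the vertical part of $\sum_i(\nabla_{X_i}L)_{X_i}$. Let $\mathrm A$ be O'Neill's integrability tensor, and put $\ip{\mathrm A^*\mathrm AU}{U}:=\sum_i\|\mathrm A_{X_i}U\|^2$. O'Neill's formulas \cite[9.36]{Bes87}, in the form of \cite[Theorem~2.2]{BL23}, give the vertical block of the Ricci endomorphism as
\begin{equation}\label{eq:vertical}
\Ric^{\mathcal V}=\Ric^{\mathsf K}+\mathrm A^*\mathrm A+L_\nu-\tau ,
\end{equation}
where $\Ric^{\mathsf K}$ belongs to the orbits. If $\mathrm A=0$, then the horizontal leaves $\Sigma$ are totally geodesic, $\tau$ is the tension field of $h|_\Sigma$, and
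\begin{equation}\label{eq:horizontal}
\ric(X,X)=\ric^\Sigma(X,X)-\|L_X\|^2+\ip{\nabla_X\nu}{X}.
\end{equation}

We extend vertical endomorphisms by zero on horizontal vectors. If $\eta$ is $\mathsf K$-invariant, then $\nabla\eta$ is horizontal and
\begin{equation}\label{eq:key}
L_{\nabla\eta}\text{ is the vertical block of }\Hess\eta .
\end{equation}
Let $F$ be a smooth $\Ad(\mathsf K)$-invariant function on $\cP(\mathfrak k)$ with gradient $F'$. We also write $F$ for the $\mathsf K$-invariant function $F\circ h$. The chain rule gives $\Delta F=\sum_i\Hess^{\cP}\!F(L_{X_i},L_{X_i})+\ip{F'}{\tau-L_\nu}$. With \eqref{eq:key} and \eqref{eq:vertical}, we obtain
\begin{align}
\ip{\nabla F}{\nabla\eta}&=\ip{F'}{\Hess\eta},\label{eq:grad}\\
\Delta F&=\sum_i\Hess^{\cP}\!F(L_{X_i},L_{X_i})+\ip{F'}{\Id+\Ric^{\mathsf K}+\mathrm A^*\mathrm A}.\label{eq:lap}
\end{align}
The simplest example is $\ell:=\frac12\log\det h$, which has gradient $\Id$ and vanishing Hessian on $\cP(\mathfrak k)$. Its use in the next lemma goes back to Rong \cite{Ron98}.

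\begin{lemma}\label{lem:free}
The group $\N$ is simply connected and acts freely on $M$.
\end{lemma}

\begin{proof}
A connected nilpotent Lie group has a unique maximal compact subgroup, which is a torus. Let $\mathsf T$ be this subgroup of $\N$. Since isotropy groups are compact and $\N$ is homotopy equivalent to $\mathsf T$, it suffices to show that $\mathsf T$ is trivial.

Suppose it is not. Take a basis $U_i$ of its integral lattice, and put $v:=\det\ip{U_i^*}{U_j^*}$. The group $\G$ normalizes $\mathsf T$ and preserves the lattice, so $v$ is a smooth invariant function. The action of $\mathsf T$ is effective, hence free on a dense open set. On this set $v=e^{2\ell}$, and $\Delta\ell\geq\dim\mathsf T$ by \eqref{eq:lap}.

The function $t\mapsto\log(1+e^{2t})$ is convex, with derivative in $(0,2)$. So $\varphi:=\log(1+v)$ satisfies $\Delta\varphi>0$ on the dense open set, and by \eqref{eq:grad} it satisfies the tameness inequality there. By continuity it is tame and subharmonic on $M$. Proposition~\ref{prop:liouville}(iii) makes it constant, a contradiction.
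\end{proof}

From now on $h$, $L$, $\mathrm A$, $\nu$ and $\tau$ refer to the $\N$-action, unless we say otherwise.

\subsection{Geometric invariant theory}
We need one result of Lauret; see \cite[Theorem~2.10, the paragraph following its proof, and Lemmas~2.15--2.17]{Lau10}. In his notation, $\bar\beta$ is $\beta/\|\beta\|^2+I$, and (iv) follows from $\Tr\beta=-1$. If $\n$ is abelian, one takes $\bar\beta=\Id$.

\begin{theorem}[Lauret]\label{thm:lauret}
Every non-zero real nilpotent Lie algebra $\n$ has a diagonalizable endomorphism $\bar\beta$, with eigenvalues $0<w_1<\dots<w_r$ and eigenspaces $\n_1,\dots,\n_r$, such that:
\begin{enumerate}
\item $[\n_i,\n_j]$ lies in the sum of those $\n_k$ with $w_k\geq w_i+w_j$;
\item every automorphism of $\n$ preserves each subspace $V_i:=\n_i\oplus\dots\oplus\n_r$;
\item $\Tr(\bar\beta D)=\Tr D$ for every derivation $D$;
\item $\Tr\bar\beta^2=\Tr\bar\beta=:\kappa$.
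\end{enumerate}
\end{theorem}

Put $w_0:=0$, let $\mu$ be the Lie bracket of $\n$, and define on $\cP(\n)$
\[
b(h):=\sum_i(w_i-w_{i-1})\,\tfrac12\log\det(h|_{V_i}),\qquad\sigma(h):=\tfrac18\|\mu\|_h^2 .
\]
Up to normalization, $b-\ell$ is the logarithmic $\beta$-volume of \cite{BL23}. Let $\beta_h$ be the gradient of $b$, and let $\Ric_h$ be the Ricci endomorphism of the left-invariant metric on $\N$ defined by $h$.

\begin{lemma}\label{lem:b}
\leavevmode
\begin{enumerate}
\item The function $b$ is convex, $\beta_h$ is positive definite, and $\Tr\beta_h=\|\beta_h\|^2=\kappa$.
\item The function $\sigma$ has gradient $\Ric_h$, and $\Hess^{\cP}\!\sigma(E,E)=\frac12\|E\cdot\mu\|^2$.
\item We have $\ip{\beta_h}{\Ric_h}\geq0$.
\item The functions $\sigma$ and $b-\ell$ are $\Aut(\n)$-invariant.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:convex}, $b$ is convex and $\beta_h$ acts by $w_i$ on the $h$-orthogonal complement of $V_{i+1}$ in $V_i$. This gives (i). Item (ii) follows from the same lemma and the formula $\ip{\Ric_h}E=\frac14\ip{E\cdot\mu}\mu$ for nilpotent Lie groups; see \cite{Lau10}.

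Take an $h$-orthonormal eigenbasis of $\beta_h$, with eigenvalues $\lambda_i$. The last formula gives
\[
\ip{\beta_h}{\Ric_h}=\tfrac14\sum_{i,j,k}(\lambda_k-\lambda_i-\lambda_j)(\mu_{ij}^k)^2 ,
\]
and each term is non-negative by Theorem~\ref{thm:lauret}(i).

The invariance of $\sigma$ is clear. For $q\in\Aut(\n)$, Theorem~\ref{thm:lauret}(ii) gives
\[
(b-\ell)(q\cdot h)-(b-\ell)(h)=\log|\det q|-\sum_i(w_i-w_{i-1})\log|\det(q|_{V_i})| .
\]
The right-hand side is a homomorphism $\Aut(\n)\to\R$ with differential $D\mapsto\Tr D-\Tr(\bar\beta D)=0$. It vanishes because the real algebraic group $\Aut(\n)$ has finitely many components.
\end{proof}

\subsection{Rigidity}
We write $\beta$ for the vertical endomorphism $x\mapsto\beta_{h_x}$. The next theorem extends the structure results of \cite{BL23} (see also \cite[Theorem~2.2]{BL25}) to all cofinite groups.

\begin{theorem}\label{thm:nil}
Under the assumptions of this section:
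\begin{enumerate}
\item $\mathrm A=0$, so the $\N$-horizontal distribution is integrable;
\item $\Hess f=\beta$ and $\nu=-\nabla f$; in particular, $L_{\nabla f}=\beta$;
\item $\Ric^\N=\beta-\Id$, and every $L_X$ is a derivation of $\n$;
\item on each horizontal leaf $\Sigma$ the map $h$ is harmonic, and
\begin{equation}\label{eq:ricSigma}
\ric^\Sigma(X,Y)=-\ip XY+\ip{L_X}{L_Y}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: $f-b$ is invariant.}
Let $\fr$ be the radical of $\g$. By Lie's theorem, the composition factors of the complexified adjoint representation of $\fr$ are finitely many characters, whose common kernel is $\n$. Automorphisms permute these characters. Hence
\begin{equation}\label{eq:finite}
\Aut(\g)\text{ acts on }\fr/\n\text{ through a finite group.}
\end{equation}
It also preserves the Killing form of $\g/\fr$. Therefore $\delta(g)=|\det(\Ad(g)|_\n)|$, and so $\ell(gx)=\ell(x)-\log\delta(g)$. The claim now follows from Proposition~\ref{prop:f} and Lemma~\ref{lem:b}(iv).

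\emph{Step 2: the identity \eqref{eq:central}.}
The function $b$ is tame by \eqref{eq:grad}, since $\|\beta\|$ is constant. By \eqref{eq:lap},
\begin{equation}\label{eq:lapb}
\Delta b-\kappa=\sum_i\Hess^{\cP}\!b(L_{X_i},L_{X_i})+\ip\beta{\Ric^\N}+\ip\beta{\mathrm A^*\mathrm A},
\end{equation}
and each term on the right is non-negative by Lemma~\ref{lem:b}. Put $I:=\int\|\nabla f\|^2dm$. Apply Proposition~\ref{prop:liouville}(i) to $b$ and Proposition~\ref{prop:liouville}(ii) to $f-b$. This gives
\[
\int\Delta b\,dm=\int\ip{\nabla f}{\nabla b}\,dm=I .
\]
By \eqref{eq:grad}, the middle integrand is $\ip\beta{\Hess f}$. By Lemma~\ref{lem:bochner}, $\int\|\Hess f\|^2dm=I$. Consequently,
\[
\int\Bigl(\|\Hess f-\beta\|^2+(\Delta b-\kappa)\Bigr)dm=(I-2I+\kappa)+(I-\kappa)=0 .
\]
So $\Hess f=\beta$, and every term in \eqref{eq:lapb} vanishes. As $\beta$ is positive definite, $\mathrm A=0$. Moreover $\Delta(f-b)=\kappa-\kappa=0$, so $f-b$ is constant by Proposition~\ref{prop:liouville}(iii).

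\emph{Step 3: the geometry of the orbits.}
Consider $u:=\sigma+\ell-b$, which defines an invariant function on $M$. Its gradient on $\cP(\n)$ is $Q:=\Ric^\N+\Id-\beta$. Step 2 and Lemma~\ref{lem:b}(i) give $\ip Q\beta=0$, so $\ip{\nabla u}{\nabla f}=0$ by \eqref{eq:grad}. Since the terms in \eqref{eq:lapb} vanish, \eqref{eq:lap} becomes
\begin{equation}\label{eq:lapu}
\Delta_fu=\Delta u=\tfrac12\sum_i\|L_{X_i}\cdot\mu\|^2+\|Q\|^2 .
\end{equation}
Use \eqref{eq:parts1} with $\eta=\eta_j^2$, and then \eqref{eq:grad}:
\[
\int\eta_j^2\|Q\|^2dm\leq-2\int\eta_j\ip Q{\Hess\eta_j}\,dm .
\]
By Cauchy--Schwarz, $\int\eta_j^2\|Q\|^2dm\leq4\int\|\Hess\eta_j\|^2dm\to0$. Hence $Q=0$, and $u$ is constant. Now \eqref{eq:lapu} gives $L_X\cdot\mu=0$, which says that $L_X$ is a derivation. This proves (iii).

Thus $dh(X)$ is tangent to an $\Aut(\n)$-orbit for every horizontal $X$. By Lemma~\ref{lem:b}(iv), $b-\ell$ is constant on $M$. So $\nu=-\nabla\ell=-\nabla f$, which completes (ii). Finally, \eqref{eq:vertical} gives $\tau=\Id+\Ric^\N-\beta=0$, and \eqref{eq:horizontal} gives \eqref{eq:ricSigma}, because $\Hess f$ vanishes on horizontal vectors.
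\end{proof}

\begin{corollary}\label{cor:semisimple}
A unimodular cofinite closed group of isometries of a complete negative-Einstein manifold has semisimple Lie algebra.
\end{corollary}

\begin{proof}
Otherwise the nilradical is non-trivial, so $\Hess f=\beta\neq0$. This contradicts Corollary~\ref{cor:volume}(i).
\end{proof}

\section{Parallel fields on the horizontal leaves}\label{sec:parallel}

In this section and the next we make the following assumption.

\begin{assumptionS}
$M$ is complete and simply connected with $\ric=-\met$. The closed subgroup $\G\subseteq\Isom(M)$ is cofinite, its Lie algebra is non-zero and solvable, and $\Ad(\G)$ acts trivially on $\g/\n$.
\end{assumptionS}

Fix an $\N$-horizontal leaf $\Sigma$. The principal bundle $M\to M/\N$ is flat, and its base is simply connected. So $\Sigma$ is isometric to $M/\N$, and $(n,x)\mapsto nx$ identifies $M$ with $\N\times\Sigma$. The metric is the orthogonal sum of the metric of $\Sigma$ and the left-invariant metrics $h_x$.

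The group $\G$ permutes the leaves, and $\N$ does so simply transitively. Hence $\G=\G_\Sigma\ltimes\N$, where $\G_\Sigma$ is the stabilizer of $\Sigma$. Its Lie algebra $\fa\cong\g/\n$ is abelian and is fixed pointwise by $\Ad(\G_\Sigma)$, and $\G^o=\N\exp(\fa)$. For $Z\in\fa$, let $\bar Z$ be the Killing field $Z^*|_\Sigma$ of $\Sigma$, and put $D_Z:=\ad Z|_\n$. Differentiating the equivariance of $h$ gives
\begin{equation}\label{eq:LZ}
L_{\bar Z}=-\tfrac12(D_Z+D_Z^t)\qquad\text{along }\Sigma,
\end{equation}
where $t$ denotes the $h$-adjoint. Let $\fe$ be the space of parallel vector fields on $\Sigma$. It contains $\nabla f$, by Theorem~\ref{thm:nil}(ii).

\begin{theorem}\label{thm:parallel}
Under Assumption S, the following hold for all $X\in T\Sigma$.
\begin{enumerate}
\item If $\xi\in\fe$, then $L_\xi:\Sigma\to\mathrm{End}(\n)$ is constant, $[L_X,L_\xi]=0$, and $\ip{L_\xi}{L_X}=\ip\xi X$.
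\item If $Z\in\fa$, then $[L_X,D_Z]=0$ and $\bar Z\in\fe$.
\end{enumerate}
\end{theorem}

For connected groups acting freely and cocompactly, the commutation relation in (ii) is proved differently in \cite[Section~5]{MW26}. We begin by transferring the Liouville theorem to $\Sigma$.

\begin{lemma}\label{lem:Sigma}
\leavevmode
\begin{enumerate}
\item A smooth $\G_\Sigma$-invariant subharmonic function on $\Sigma$ is constant if its $\N$-invariant extension to $M$ is tame.
\item If $F:\cP(\n)\to\R$ is smooth, convex, Lipschitz and $\Ad(\G_\Sigma)$-invariant, then $F\circ h$ is constant on $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The extension $\varphi$ in (i) is $\G$-invariant. Since $\nu=-\nabla f$, we have $\Delta_f\varphi=\Delta^\Sigma\varphi$ along $\Sigma$, so Proposition~\ref{prop:liouville}(iii) applies.

In (ii), the function $F\circ h|_\Sigma$ is $\G_\Sigma$-invariant, and it is subharmonic because $h|_\Sigma$ is harmonic. Along $\Sigma$, its extension satisfies $\ip{\nabla\varphi}{\nabla\eta}=\ip{F'}{L_{\nabla\eta}}$ for every $\N$-invariant $\eta$. As $F'$ is bounded, $\varphi$ is tame by \eqref{eq:key}.
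\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parallel}]
We use the connection $\nabla_XE=X(E)+[L_X,E]$ on maps $E:\Sigma\to\mathrm{End}(\n)$; see Appendix~\ref{app}.

(i) A parallel field lies in the kernel of $\ric^\Sigma$, so \eqref{eq:ricSigma} gives the last identity. In particular, $\|L_\xi\|$ is constant. The flow of $\xi$ is isometric, so $L_\xi=dh(\xi)$ is a Jacobi field along the harmonic map $h$. By the Jacobi equation and \eqref{eq:curv},
\[
0=\tfrac12\Delta^\Sigma\|L_\xi\|^2=\|\nabla L_\xi\|^2+\sum_i\|[L_{X_i},L_\xi]\|^2 .
\]
Both terms vanish, and hence so does $X(L_\xi)$.

(ii) Put $D:=D_Z$. It commutes with $\Ad(\G_\Sigma)|_\n$. By Lemma~\ref{lem:convex}, we may apply Lemma~\ref{lem:Sigma}(ii) to $F(h)=\log(1+\|D\|_h^2)$. So $\|D\|^2_h$ is constant on $\Sigma$. Since $h$ is harmonic, Lemma~\ref{lem:convex} gives
\[
0=\Delta^\Sigma\|D\|_h^2=4\sum_i\|[L_{X_i},D]\|^2 .
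\]
Thus $D$ commutes with every $L_X$, and $\nabla D=0$. The connection is metric, so $E:=L_{\bar Z}$ is parallel by \eqref{eq:LZ}. Let $c$ be the constant $\|E\|^2$, and put $z:=\|\bar Z\|^2$.

We claim that $z\geq c$. We may assume that $c>0$. Following \cite{MW26}, consider the one-form $\omega(X):=\ip E{L_X}$ on $\Sigma$, which we identify with its dual vector field. Its derivative $\nabla\omega=\ip E{\nabla dh}$ is symmetric and trace-free, so $\omega$ is closed and coclosed. Also $\|\omega\|^2=\ip E{L_\omega}\leq\sqrt c\,\|L_\omega\|$. Bochner's formula and \eqref{eq:ricSigma} now give, for $u:=\|\omega\|^2$,
\[
\tfrac12\Delta^\Sigma u\geq\|L_\omega\|^2-u\geq u^2/c-u .
\]
The manifold $\Sigma$ is complete, with Ricci curvature at least $-1$. Apply the Omori--Yau principle \cite{CY75} to the infimum of $v:=(1+u)^{-1/2}$, and note that $(1+u)^{-2}\Delta^\Sigma u=6\|\nabla v\|^2-2v\Delta^\Sigma v$. We obtain a sequence of points along which $u\to\sup u$ and $\limsup\,(u^2/c-u)/(1+u)^2\leq0$. Hence $u\leq c$. It follows that $c=\omega(\bar Z)\leq\sqrt{cz}$, which proves the claim.

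Bochner's formula for Killing fields and \eqref{eq:ricSigma} give $\frac12\Delta^\Sigma z=\|\nabla\bar Z\|^2+z-c$. Since $\nabla\bar Z$ is skew-symmetric, $\|\nabla z\|^2\leq2z\|\nabla\bar Z\|^2$. So the $\G_\Sigma$-invariant function $\varphi:=\log(1+z)$ satisfies
\[
\Delta^\Sigma\varphi\geq\frac{2\|\nabla\bar Z\|^2}{(1+z)^2}+\frac{2(z-c)}{1+z}\geq0 .
\]
If $\eta$ is invariant or equal to $f$, then $Z^*\eta$ is constant. Therefore, along $\Sigma$,
\[
\ip{\nabla z}{\nabla\eta}=-2\ip{\nabla_{Z^*}Z^*}{\nabla\eta}=2\Hess\eta(Z^*,Z^*).
\]
This gives $|\ip{\nabla\varphi}{\nabla\eta}|\leq2\|\Hess\eta\|$. By Lemma~\ref{lem:Sigma}(i), $\varphi$ is constant, and hence $\nabla\bar Z=0$.
\end{proof}

\section{Proof of Theorem A: the solvable case}\label{sec:solvable}

\begin{theorem}\label{thm:solvable}
Suppose that Assumption S holds and that $\G$ is almost inner. Then $M$ is a Riemannian product $H\times B$, where $\G^o$ acts transitively on $H$ and trivially on $B$, and $H$ is a simply connected solvable Lie group with a left-invariant metric. Every element of $\G$ centralizing $\G^o$ has the form $\Id_H\times\gamma_B$.
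\end{theorem}

\begin{proof}
The elements $g$ with $\Ad(g)\in\Ad(\G^o)$ form an open subgroup of finite index, which contains the centralizer of $\G^o$. By Lemma~\ref{lem:cofinite}(ii) we may replace $\G$ by this subgroup. Thus $\Ad(\G)=\Ad(\G^o)$.

\emph{Step 1: $\Ad(\G_\Sigma)|_\n=\{e^{D_Z}:Z\in\fa\}$.}
The endomorphism $\beta=L_{\nabla f}$ is $\G$-equivariant, and it is constant on $\Sigma$ by Theorem~\ref{thm:parallel}(i). So its value on $\Sigma$ commutes with $\Ad(\G_\Sigma)|_\n$. Given $g\in\G_\Sigma$, write $\Ad(g)=\Ad(n)\Ad(\exp Z)$ with $n\in\N$ and $Z\in\fa$. Then $\Ad(n)|_\n-\Id$ commutes with $\beta$, so it preserves the eigenspaces of $\beta$. It also maps each $V_i$ into $V_{i+1}$, by Theorem~\ref{thm:lauret}(i) and $w_1>0$. Hence it vanishes.

\emph{Step 2: $h(\Sigma)$ lies in a flat.}
Put $\bar\fa:=\{\bar Z:Z\in\fa\}\subseteq\fe$, and let $x\in\Sigma$. By Theorem~\ref{thm:parallel}(ii), each $D_Z$ commutes with its $h_x$-symmetric part $-L_{\bar Z}$. So the $\Ad(\G_\Sigma)$-orbit of $h_x$ is
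\[
O_x=\{e^{-L_\xi}\cdot h_x:\xi\in\bar\fa\}.
\]
The $L_\xi$ are self-adjoint and commute. Thus $O_x$ is a closed, flat, totally geodesic submanifold of $\cP(\n)$, with tangent space $\{L_\xi:\xi\in\bar\fa\}$ at $h_x$.

Fix $x_0\in\Sigma$. The distance to $O_{x_0}$ is convex and has smooth square \cite{BO69}. So Lemma~\ref{lem:Sigma}(ii) applies to $F=\sqrt{1+d(\cdot,O_{x_0})^2}$, and shows that $h(\Sigma)\subseteq O_{x_0}$. In particular, $O_x=O_{x_0}$ for all $x\in\Sigma$.

\emph{Step 3: the splitting.}
By de Rham's theorem, $\Sigma=\bar\fa\times B$ isometrically, where $\bar\fa$ acts by translations. Let $Y$ be tangent to $B$. By Step 2, $L_Y=L_\xi$ for some $\xi\in\bar\fa$. Theorem~\ref{thm:parallel}(i) then gives
\[
\|L_Y\|^2=\ip{L_\xi}{L_Y}=\ip\xi Y=0 .
\]
So $h$ does not depend on the $B$-coordinate, and $M$ is the Riemannian product of $H:=\N\times\bar\fa$ and $B$. The group $\G^o=\N\exp(\fa)$ acts on the first factor only. If $\fa_1\subseteq\fa$ is a complement to the kernel of $Z\mapsto\bar Z$, then the solvable group $\N\exp(\fa_1)$ acts simply transitively on the contractible manifold $H$.

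\emph{Step 4: the centralizer.}
The $B$-component $\xi$ of $\nabla f$ is parallel, so $\|\xi\|=\|L_\xi\|=0$. Hence $\nabla f=\bar Z$ for some $Z\in\fa$. The symmetric part of $D_Z$ is $-\beta$, so $e^{D_Z}$ fixes no non-zero vector.

Let $\gamma$ centralize $\G^o$, and write $\gamma=\exp(U)g$ with $U\in\n$ and $g\in\G_\Sigma$. Then $\Ad(\exp U)=\Ad(g)^{-1}$ fixes $Z$. So $\exp U$ commutes with $\exp Z$, which gives $e^{D_Z}U=U$ and $U=0$. Thus $\gamma$ preserves $\Sigma$, and $h_{\gamma x}=\Ad(\gamma)\cdot h_x=h_x$.

We have $h_{(\xi,y)}=e^{-L_\xi}\cdot h_{(0,y)}$, where $h_{(0,y)}$ is independent of $y$ and $\|L_\xi\|=\|\xi\|$. So $h_{(\xi,y)}$ determines $\xi$, and $\gamma$ preserves the $\bar\fa$-coordinate on $\Sigma$. Since $\gamma$ permutes the $\G^o$-orbits, it is a product isometry $\gamma_H\times\gamma_B$. Now $\gamma_H$ has a fixed point and commutes with a transitive group, so it is the identity.
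\end{proof}

\section{Proof of Theorem A: the general case}\label{sec:general}

\subsection{Reduction to the solvable case}

\begin{lemma}\label{lem:borel}
Let $\G$ be a Lie group of positive dimension. It has a closed subgroup $\PP$, with non-zero solvable Lie algebra $\fp$, such that:
\begin{enumerate}
\item $\G/\PP$ is compact, and $\PP$ contains the centralizer of $\G^o$;
\item every subalgebra of $\g$ containing $\fp$ is its own normalizer;
\item $\Ad(\PP)$ acts trivially on the quotient of $\fp$ by its nilradical;
\item if $\G$ is almost inner, then so is $\PP$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the structure theory in \cite[Chapter~VI]{Kna02}. Let $\fr$ be the radical of $\g$, and take an Iwasawa decomposition $\g/\fr=\mathfrak k_0\oplus\fa_0\oplus\n_0$. Let $\mathfrak t_0$ be maximal abelian in the centralizer of $\fa_0$ in $\mathfrak k_0$. Let $\fp\subseteq\g$ be the preimage of the solvable subalgebra $\fp_0:=\mathfrak t_0\oplus\fa_0\oplus\n_0$.

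The Cartan subalgebra $\mathfrak t_0\oplus\fa_0$ acts semisimply on $\g/\fr$, and is its own zero weight space. So it annihilates no non-zero vector in the quotient of $\g/\fr$ by a subalgebra containing $\fp_0$. This proves (ii). In particular, the normalizer $\PP_1$ of $\fp$ in $\G$ has Lie algebra $\fp$.

All choices of $\fp_0$ are conjugate under the adjoint group $\mathsf K_0\mathsf A_0\N_0$ of $\g/\fr$. Here $\mathsf K_0$ is compact and $\mathsf A_0\N_0$ normalizes $\fp_0$. So the $\G$-orbit of $\fp_0$ in the Grassmannian is a $\mathsf K_0$-orbit, and $\G/\PP_1$ is compact. Let $\PP$ be the kernel of the action of $\PP_1$ on the quotient of $\fp$ by its nilradical. It has finite index in $\PP_1$, by \eqref{eq:finite} applied to $\fp$. This gives (i) and (iii).

For (iv), it suffices to show that $\Ad_\g(\PP^o)$ has finite index in the stabilizer of $\fp$ in $\Ad(\G^o)$. Write $\Ad(\G^o)=\mathsf L\cdot\Ad(\mathsf R)$, where $\mathsf R\subseteq\PP^o$ is the radical of $\G^o$ and $\mathsf L$ is a Levi subgroup. Being linear and semisimple, $\mathsf L$ has finite center, so it is a finite cover of the adjoint group of $\g/\fr$. The stabilizer of $\fp_0$ in that adjoint group is an open subgroup of a real algebraic group. Hence the stabilizer of $\fp$ in $\mathsf L$ has finitely many components. By (ii), its identity component lies in $\Ad_\g(\PP^o)$.
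\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Rescale so that $\ric=-\met$. If $\G$ is discrete, the theorem is Corollary~\ref{cor:volume}(i), so assume that $\dim\G>0$. If $\G$ is unimodular, then $\g$ is semisimple by Corollary~\ref{cor:semisimple}, and has a finite outer automorphism group. Thus $\G$ is almost inner in either case.

The lifted group $\widetilde\G$ has the same Lie algebra and adjoint image as $\G$, and it is cofinite by Lemma~\ref{lem:cofinite}(iii). Choose $\PP\subseteq\widetilde\G$ as in Lemma~\ref{lem:borel}. By Lemma~\ref{lem:cofinite}(ii), the pair $(\widetilde M,\PP)$ satisfies the hypotheses of Theorem~\ref{thm:solvable}. So $\widetilde M=H\times\widetilde B$, where $\PP^o$ acts transitively on $H$ and trivially on $\widetilde B$.

Since $\widetilde M$ has no Euclidean de Rham factor, $\Isom(\widetilde M)^o=\Isom(H)^o\times\Isom(\widetilde B)^o$; see \cite[Chapter~VI, Theorem~3.5]{KN63}. The elements of $\g$ acting trivially on $\widetilde B$ form an ideal containing $\fp$. By Lemma~\ref{lem:borel}(ii), this ideal is $\g$. So $\widetilde\G^o$ acts trivially on $\widetilde B$.

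The centralizer of $\widetilde\G^o$ in $\widetilde\G$ lies in $\PP$, so it acts trivially on $H$ by Theorem~\ref{thm:solvable}. It contains the deck group $\pi$, which is discrete and normal. Hence $M=H\times B$ with $B:=\widetilde B/\pi$. The center of $\widetilde\G^o$ acts trivially on both factors, so it is trivial, and $\G^o\cong\widetilde\G^o$. This proves the splitting and (i). Item (ii) is Corollary~\ref{cor:volume}(ii).

In (iii), the group $\G^o$ is semisimple and centerless. Let $\mathsf K$ be a maximal compact subgroup containing an isotropy group $\G^o_x$. The contractible space $H=\G^o/\G^o_x$ is homotopy equivalent to the closed manifold $\mathsf K/\G^o_x$, which is therefore a point. So $H=\G^o/\mathsf K$ is a symmetric space of non-compact type. As the action is effective, $\G^o$ has no compact factors.
\end{proof}

\subsection{Consequences of the splitting}
Let $\G\subseteq\Isom(M)$ be a closed subgroup containing a discrete subgroup $\Gamma$ with $\mathrm{vol}(M/\Gamma)<\infty$. Then $\G$ is cofinite by Lemma~\ref{lem:cofinite}. It acts freely and properly on the orthonormal frame bundle, preserving a smooth measure which is finite modulo $\Gamma$. On a tube around an orbit, this measure is the product of a Haar measure and a measure on a slice. So $\Gamma$ is a lattice in $\G$. In particular, $\G$ is unimodular, and Theorem~\ref{thm:A} applies.

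\begin{proof}[Proof of Corollary~\ref{cor:B}]
Write the manifold as $M/\Gamma$ with $M$ simply connected, and take $\G=\Isom(M)$. Then $M=H\times B$ with $H$ symmetric. Since $\G^o$ acts trivially on $B$, the group $\Isom(B)$ is discrete. Since $\G$ permutes the $\G^o$-orbits, $\G=\Isom(H)\times\Isom(B)$. After passing to a subgroup of finite index, we may assume that $\Gamma\subseteq\G^o\times\Isom(B)$.

As $\G^o$ is open, $\Gamma_1:=\Gamma\cap\G^o$ is a lattice in $\G^o$. By the Borel density theorem \cite[Chapter~V]{Rag72}, its normalizer in $\G^o$ is discrete, and so contains $\Gamma_1$ with finite index. The projection of $\Gamma$ to $\G^o$ lies in this normalizer. The elements of $\Gamma$ projecting into $\Gamma_1$ therefore form a subgroup of finite index. This subgroup is $\Gamma_1\times(\Gamma\cap\Isom(B))$, and it defines the required cover.

Einstein metrics are real analytic \cite[5.26]{Bes87}, so a local Killing field extends to $M$ by \cite{Nom60}. If it is non-zero, then $\dim H>0$. If $M$ is also irreducible, then $M=H$.
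\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
By the Schwarz lemma for volume forms, a complete K\"ahler--Einstein metric with a given negative constant is unique \cite{MY83}. So $\G=\Aut(\Omega)$ is a closed group of isometries, and $\Omega=H\times B$ as in Theorem~\ref{thm:A}.

As $H$ has negative Ricci curvature, $TH$ is spanned by the images of the curvature operators $R(u,v)$ with $u,v\in TH$. The complex structure commutes with these operators, so it preserves $TH$ and $TB$. Being parallel, it is a product structure. Thus $H$ is a Hermitian symmetric space of non-compact type, that is, a bounded symmetric domain. Finally, $\Aut(B)^o\subseteq\G^o$ acts trivially on $B$, so $\Aut(B)$ is discrete.
\end{proof}

\section{Twisted products}\label{sec:twisted}

To identify the orbits in Theorem~\ref{thm:D}, we need a fact about Killing fields on twisted products.

\begin{lemma}\label{lem:killing}
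Let $\Ss=\R^k\ltimes\N$ be a simply connected solvable Lie group with $[\Ss,\Ss]=\N$. Give $\Ss\times B$ a metric $\Phi+\met_B$, where each $\Phi(y)$ is the orthogonal sum of a fixed inner product on $\R^k$ and an inner product on $\n$. Suppose that $B$ is connected and has no non-zero parallel vector field. If some Killing field is not everywhere tangent to the slices $\Ss\times\{y\}$, then some Killing field projects to a non-zero Killing field of $B$.
\end{lemma}

\begin{proof}
The submanifolds $\{s\}\times B$ are totally geodesic. So the $B$-component of a Killing field $U$ is a map $U^\perp$ from $\Ss$ to the space of Killing fields of $B$.

Let $V$ be the left-invariant field on $\Ss$ defined by an element of $\R^k$. By the form of $\Phi$, we have $V=\nabla\lambda$ on $\Ss\times B$, for a homomorphism $\lambda:\Ss\to\R$. As $U$ is Killing, $[U,V]=\nabla(U\lambda)$. Taking $B$-components gives $V(U^\perp)=-\nabla^B(U\lambda)$. So each value of $V(U^\perp)$ is both a Killing field and a gradient on $B$. It is therefore parallel, hence zero. In particular, $U^\perp$ is constant on the subgroup $\R^k$.

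The maps $U^\perp$ form a non-zero finite-dimensional space, on which $\Ss$ acts by left translations. By Lie's theorem, its complexification contains an element $w\neq0$ with $w(s)=\chi(s)w(e)$ for a character $\chi$ of $\Ss$. This character is trivial on $[\Ss,\Ss]$ and, by the previous paragraph, on $\R^k$. So $w$ is constant, and its real or imaginary part gives the required field.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:D}}
If $\G$ is discrete, take $\Ss$ trivial and use Corollary~\ref{cor:volume}(i). Otherwise choose $\PP\subseteq\G$ as in Lemma~\ref{lem:borel}. It satisfies Assumption S, and we use the notation of Section~\ref{sec:parallel} for it. By de Rham's theorem, $\Sigma=\fe\times B$, where $B$ has no non-zero parallel vector field.

By Theorems~\ref{thm:nil}(iii) and~\ref{thm:parallel}(i), the $L_\xi$ with $\xi\in\fe$ are constant commuting derivations, and $h_{x+\xi}=e^{-L_\xi}\cdot h_x$. Let $\alpha_\xi$ be the automorphism of $\N$ with differential $e^{-L_\xi}$. Then
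\[
(n,x)\longmapsto(\alpha_\xi(n),x+\xi)
\]
is an isometry of $M=\N\times\Sigma$. Together with $\N$, these isometries generate a group $\Ss=\fe\ltimes\N\subseteq\G^o$, which acts freely with orbits $\N\times\fe\times\{y\}$. This identifies $M$ with $(\Ss\times B,\Phi+\met_B)$, where $\Phi(y)$ is the orthogonal sum of the inner product of $\fe$ and $h_{(0,y)}$. Since $L_{\nabla f}=\beta$ is invertible, $[\Ss,\Ss]=\N$.

The map $h$ is harmonic on $\Sigma$ and sends lines in the factor $\fe$ to geodesics. So its restriction to $B$ is harmonic. As $\cP(\n)\subseteq\cP(\fs)$ is totally geodesic, $\Phi$ is harmonic. Together with \eqref{eq:ricSigma}, this proves (ii).

For $Y$ tangent to $B$ we have $\Tr L_Y=\ip{\nabla f}Y=0$, because $\nabla f\in\fe$. So the slices are minimal. Formula \eqref{eq:vertical} for the $\Ss$-action now gives $\Ric^\Ss=-\Id$.

Extend $L_Y$ by zero on $\fe$. It commutes with the $L_\xi$, so it is a derivation of $\fs$. Along a path $y(t)$ in $B$, the solution of $q'=-L_{y'}q$ with $q(0)=\Id$ therefore consists of automorphisms of $\fs$. Differentiation shows that $\Phi(y(t))(q(t)\cdot,q(t)\cdot)$ is constant. So the slices are pairwise isometric.

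Let $\mathfrak i\subseteq\g$ be the subalgebra of Killing fields tangent to all slices. It contains $\fp=\fa\oplus\n$, by Theorem~\ref{thm:parallel}(ii). If $\mathfrak i\neq\g$, then Lemma~\ref{lem:killing} gives a Killing field outside $\mathfrak i$ which projects to $B$. Such a field normalizes $\mathfrak i$, contradicting Lemma~\ref{lem:borel}(ii). Hence the slices are the $\G^o$-orbits, and (i) is proved. Item (iii) follows from Corollary~\ref{cor:volume}(ii).

If $\Phi$ is not constant, then some trace-free $L_Y$ is non-zero, so $\dim\n\geq2$. Also $\dim\fe\geq1$, and $\dim B\geq2$ because $B$ is simply connected and has no parallel field. Thus $\dim M\geq5$.

\subsection{The examples}
It remains to prove the last sentence of Theorem~\ref{thm:D}. We use a special case of the construction in \cite{LT25}, and determine the orbits of its isometry group.

Take a non-constant holomorphic map $C\to C'$ between closed Riemann surfaces of genus at least two, with at least one branch point. Let $B$ be the universal cover of $C$. Identify the universal cover of $C'$ with the totally geodesic hyperbolic plane $\{\det=1\}\subseteq\cP(\R^2)$. We obtain a holomorphic map $\phi$ from $B$ to this plane. As a map into $\cP(\R^2)$, it is harmonic for every conformal metric on $B$.

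Write $\phi^*\met_{\mathrm{sym}}=\varepsilon\,\met_0$, where $\met_0$ is the hyperbolic metric and $\varepsilon\geq0$ descends to $C$. The equation $\Delta_{\met_0}u=e^{2u}-1-\varepsilon$ has a solution on $C$, since $0$ is a subsolution and large constants are supersolutions. Then $\met_B:=e^{2u}\met_0$ satisfies $\ric^B=-\met_B+\phi^*\met_{\mathrm{sym}}$. For $d\geq2$, put
\[
M:=\R^d\times\R\times B,\qquad\met:=e^{2t/\sqrt d}\bigl(\phi\oplus\met_{\R^{d-2}}\bigr)+dt^2+\met_B .
\]
For the $\R^d$-action we have $\mathrm A=0$, $\tau=0$, $L_{\partial_t}=\Id/\sqrt d$ and $\nu=-\sqrt d\,\partial_t$, and $\Tr L_Y=0$ for $Y\in TB$. The mixed Ricci terms vanish, because $-\Id$ on $\R^d$ is an isometry. So \eqref{eq:vertical} and \eqref{eq:horizontal}, which hold for any invariant metric, give $\ric=-\met$.

The group $\Ss=\R\ltimes\R^d$ acts isometrically and simply transitively on the slices $\R^d\times\R\times\{y\}$. For each $\gamma\in\pi_1(C)$ there is $q\in\mathsf{SL}_2(\R)$ with $\phi\circ\gamma=q\cdot\phi$, and $(x,t,y)\mapsto((q\oplus\Id)x,t,\gamma y)$ is an isometry. Thus $\Isom(M)$ acts cocompactly.

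The curvature of $B$ equals $-1$ exactly at the zeros of $d\phi$, which form an infinite discrete set. A Killing field of $B$ vanishes on this set. Its flow consists of conformal automorphisms of a disc, so the field is zero. By Lemma~\ref{lem:killing}, the slices are the orbits of $\Isom(M)^o$. They are not totally geodesic, because $\phi$ is not constant. Hence $\Phi$ is non-constant in any presentation of $M$ as in Theorem~\ref{thm:D}. \qed

\appendix
\section{The symmetric space of inner products}\label{app}

Let $V$ be a finite-dimensional real vector space. The group $\mathsf{GL}(V)$ acts on the space $\cP(V)$ of inner products by $q\cdot h:=h(q^{-1}\cdot,q^{-1}\cdot)$. We identify an $h$-self-adjoint endomorphism $E$ with the tangent vector $2h(E\cdot,\cdot)$ at $h$, and put $\met_{\mathrm{sym}}(E,E'):=\Tr(EE')$. The following facts are standard; compare \cite[Appendix~A]{MW26}.

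The space $\cP(V)$ is a simply connected symmetric space. Its geodesics are $h_t=h(e^{tE}\cdot,e^{tE}\cdot)$, and its curvature is given by
\begin{equation}\label{eq:curv}
\ip{R(E,E')E'}E=-\|[E,E']\|^2 .
\end{equation}
For a map $h:\Sigma\to\cP(V)$ with $dh(X)=L_X$, the connection $\nabla_X=X+L_X$ on $\Sigma\times V$ preserves $h$. On endomorphisms it is $\nabla_XE=X(E)+[L_X,E]$. On self-adjoint endomorphisms this is the pull-back of the Levi-Civita connection.

For a tensor $T$ on $V$, let $E\cdot T$ denote the natural action of $E\in\mathrm{End}(V)$. For example, $E\cdot D=[E,D]$ for an endomorphism $D$, and $E\cdot\mu=E\mu(\cdot,\cdot)-\mu(E\cdot,\cdot)-\mu(\cdot,E\cdot)$ for a bracket $\mu$.

\begin{lemma}\label{lem:convex}
\leavevmode
\begin{enumerate}
\item The function $h\mapsto\|T\|_h^2$ has differential $2\ip{E\cdot T}T$ and Hessian $4\|E\cdot T\|^2$ in the direction $E$. The function $\log(1+\|T\|_h^2)$ is convex and Lipschitz.
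\item Let $V'\subseteq V$ be a subspace with a fixed basis. The function $\frac12\log\det(h|_{V'})$ is convex, and its gradient is the $h$-orthogonal projection onto $V'$. If $V'=V$, its Hessian vanishes.
\end{enumerate}
\end{lemma}

\begin{proof}
Along the geodesic $h_t$ we have
\[
\|T\|^2_{h_t}=\|e^{tE}\cdot T\|_h^2=\sum_\lambda e^{2\lambda t}\|T_\lambda\|_h^2 ,
\]
where $T=\sum T_\lambda$ is the decomposition into eigenvectors for the action of $E$. This gives both derivatives. The logarithm of a positive combination of exponentials is convex, and $|\lambda|\leq k\|E\|$ if $T$ has order $k$. This proves (i).

For (ii), take for $T$ the exterior product of the basis vectors of $V'$. Then $\|T\|_h^2$ is a constant multiple of $\det(h|_{V'})$, and $\ip{E\cdot T}T=\Tr(\pi E)\|T\|^2$, where $\pi$ is the orthogonal projection onto $V'$. If $V'=V$, the sum above has only one term.
\end{proof}

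\end{document}
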